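\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\fr}{fr}
\DeclareMathOperator{\coho}{H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Om}{\mathcal O}
\newcommand{\g}{\mathfrak g}
\newcommand{\p}{\mathfrak p}
\newcommand{\T}{\mathcal T}
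\newcommand{\Qpb}{\overline{\Q}_p}
\newcommand{\rrho}{\overline{\rho}}

\begin{document}

\title{Lifting Galois representations with exactly prescribed local behaviour}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $p$ be an odd prime, $\Om$ the ring of integers of a finite extension of $\Q_p$, with uniformizer $\pi$, and $F$ a number field. Consider a representation of $G_F$ modulo $\pi^s$ whose projective residual representation does not cut out $\zeta_p$. We prove that it has a finitely ramified lift to $\Om$ whose local restrictions lie in arbitrarily chosen analytic families of local lifts, as soon as the expected dimension of this problem is nonnegative. A family may consist of a single representation. We deduce that local $p$-adic Galois representations are global. Every irreducible representation of $G_{\Q_p}$ extends to a finitely ramified representation of any imaginary quadratic field in which $p$ splits. Every representation of $G_{\Q_p}$ is a direct summand of the restriction of an irreducible, finitely ramified representation of $G_\Q$.
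\end{abstract}

\maketitle

\section{Introduction}

This article takes up the problem studied by Camporino in \cite{Cam}. There an odd, nearly ordinary representation $G_\Q\to\GL_2(\Om/\pi^s)$ with large image is lifted to a ramified coefficient ring $\Om$. The lift agrees on inertia with local lifts chosen in advance, provided these are not ``bad'', and the case of other base fields is left open. Behind this lies a general question: how much of the local behaviour of a finitely ramified $p$-adic representation can be dictated \emph{exactly}? For characters this is a matter of class field theory, and in positive characteristic one has the extension theorem of Katz and Gabber \cite{Katz}. We show that over number fields, for odd $p$ and under one hypothesis on roots of unity, one can dictate as much as a count of dimensions allows.

Ramakrishna's method \cite{Ram99,Ram02} asks for a set $C_v$ of local lifts at each place and a subspace $N_v$ preserving it, and then makes the map
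\begin{equation}\label{eq:surj}
\coho^1(G_{F,T},\ad^0\rrho)\longrightarrow\bigoplus_{v\in T}\coho^1(G_v,\ad^0\rrho)/N_v
\end{equation}
surjective by enlarging $T$. There are two obstacles to using it here. A condition as rigid as ``isomorphic to a given representation'' is in general singular modulo $\pi$. Moreover, some cohomology classes come from the image of the representation itself, and the usual auxiliary primes do not see them. The class $f$ of \cite{Cam} is an example.

The point of this work is that nothing at all needs to be assumed about the local conditions modulo $\pi$. Any analytic family of local representations can serve as a local condition, and the only invariant that matters is computed in characteristic $0$. We state the results for $\GL_n$, with the determinant fixed throughout.

\begin{defi}
A \emph{family} through $\rho_v:G_v\to\GL_n(\Om)$ is a continuous homomorphism $\varphi:G_v\to\GL_n(\Om[[y_1,\dots,y_h]])$, with $h\ge0$, which has constant determinant and equals $\rho_v$ at $y=0$. Its \emph{members} are its specializations at the points $y\in(\pi\Om)^h$. The derivatives of $\varphi$ at $0$ span a subspace $L(\varphi)$ of $\coho^1(G_v,\ad^0\rho_v[1/p])$, and the \emph{index} of $\varphi$ is
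\[
\delta(\varphi)=\dim L(\varphi)-\dim\coho^0(G_v,\ad^0\rho_v[1/p]).
\]
\end{defi}

Our first main result is the following (see Theorem \ref{main}, which also covers other reductive groups).

\begin{thm*}
Let $p$ be odd, $F$ a number field and $\rho_s:G_F\to\GL_n(\Om/\pi^s)$ a continuous representation. Assume that the field cut out by the projectivization of $\rrho$ does not contain $\zeta_p$. Let $S$ be a finite set of places containing those above $p\infty$ and those where $\rho_s$ or the fixed determinant ramifies. For each $v\in S$ let $\varphi_v$ be a family through a lift of $\rho_s|_{G_v}$. If $\sum_{v\in S}\delta(\varphi_v)\ge0$, then there is a continuous $\rho:G_F\to\GL_n(\Om)$ such that:
\begin{itemize}
\item $\rho$ reduces to $\rho_s$ and is unramified at all but finitely many places.
\item For every $v\in S$, $\rho|_{G_v}$ is isomorphic over $\Om$ to a member of $\varphi_v$.
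\item The image of $\rho$ contains an open subgroup of $\SL_n(\Om)$.
\end{itemize}
\end{thm*}

The residual representation may be reducible, or even trivial, and no oddness is assumed. The coefficient ring is not enlarged. Prescribing inertia at a place $v\nmid p$ always has index $0$, so there are no bad local lifts.

The main novelty comes from taking $h=0$, which prescribes $\rho$ on a whole decomposition group. This leads to a theorem of Grunwald--Wang type for $p$-adic representations (Corollary \ref{GW}). Our second main result consists of two of its forms (see Corollaries \ref{imag} and \ref{summand}).

\begin{thm*}
Let $p$ be odd and let $r:G_{\Q_p}\to\GL_n(\Qpb)$ be a continuous representation.
\begin{itemize}
\item Assume that the endomorphisms of $r$ are scalars, as happens when $r$ is irreducible. Let $F$ be an imaginary quadratic field in which $p=\p\bar\p$ splits. Then $r\simeq\rho|_{G_\p}$ for an irreducible, finitely ramified $\rho:G_F\to\GL_n(\Qpb)$.
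\item With no assumption on $r$, it is a direct summand of $\rho|_{G_p}$ for an irreducible, finitely ramified $\rho:G_\Q\to\GL_{5n}(\Qpb)$.
\end{itemize}
\end{thm*}

The lifting theorem is proved in two stages. We first climb to a large exponent $N$, adding auxiliary primes at each power of $\pi$. These primes are chosen so that their local conditions are singular only to a bounded extent. We then add further primes until the dual Selmer group modulo a fixed power $\pi^m$ is killed by $\pi^{m-1}$. This replaces the surjectivity of (\ref{eq:surj}), and a successive approximation finishes the proof with no new ramification.

Several ingredients are taken from earlier work. The pigeonhole argument of the first stage is the doubling method of Khare, Larsen and Ramakrishna \cite{KLR}, which has a precursor in \cite{Neu}. Auxiliary primes with trivial residual Frobenius were introduced in \cite{HR}. The second stage follows the relative deformation theory of Fakhruddin, Khare and Patrikis \cite{FKP1,FKP2}, including their use of Lazard's theorem.

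The closest results are those of \cite{KR,FKP1,FKP2}. For $p$ large and under hypotheses on $\rrho$, Fakhruddin, Khare and Patrikis obtain finitely ramified lifts which lie on prescribed local components and approximate given local lifts to any finite precision. For $\GL_2$, components can be prescribed without auxiliary primes \cite{EGPZ}. Residual representations can be globalized over a field that depends on them \cite[Appendix A]{EG}, and patching \cite{CEGGPS} then reaches all their local lifts, but only in a limit which carries no global Galois representation. As far as we know, the second theorem above is new even for $n=2$.

We do not treat $p=2$. We also do not prove that the inequality on indices is necessary for general local data, although the expected dimension of global deformation spaces suggests it. The representations we construct are usually not geometric, and we make no claim about their automorphy.

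The plan is as follows. Section 2 contains the basic lemma on families and the families used at places $q\nmid p$. Section 3 gives families at $p$. Section 4 proves the lifting theorem, with one subsection for each stage. Section 5 applies it to the globalization of local representations.

\subsection{Notation and conventions}
The prime $p$ is odd, and $E/\Q_p$ is a finite extension with ring of integers $\Om$, uniformizer $\pi$, residue field $k$ and valuation $\val(\pi)=1$. The $p$-adic cyclotomic character is $\varepsilon$. At a finite place $q\nmid p$ of $F$ we write $Nq$ for the norm, $\sigma_q$ for an arithmetic Frobenius and $\tau_q$ for a generator of tame inertia. We are free to choose the decomposition group of an auxiliary place, so by Chebotarev's theorem $\sigma_q$ can be any given element of a finite quotient of $G_F$.

Let $H$ be a split connected reductive group over $\Om$ whose derived group $H'$ is simply connected with irreducible root system. Examples are $\GL_n$ for $n\geq 2$ and $\mathrm{GSp}_{2n}$. Let $\nu:H\to H/H'$ be the quotient map. We fix a finitely ramified character $\theta:G_F\to(H/H')(\Om)$. All representations are continuous and satisfy $\nu\circ\rho=\theta$. We put
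\[
\g=\mathrm{Lie}(H'),\quad d=\mathrm{rank}_\Om\,\g,\quad \g_m=\g/\pi^m\g,\quad \g_E=\g[1/p],\quad U_j=\ker\big(H'(\Om)\to H'(\Om/\pi^j)\big).
\]
For $m\le j$ we identify $\g_m$ with $U_j/U_{j+m}$ and write $X\mapsto1+\pi^jX$. Families and their indices are defined as above, with $H$ and $\g_E$ in place of $\GL_n$ and $\ad^0[1/p]$.

Fix a split maximal torus $\mathbf T$ of $H$ and let $\mathfrak t=\mathrm{Lie}(\mathbf T\cap H')$. For a root $\alpha$ we have a root homomorphism $u_\alpha$, a root vector $X_\alpha$ and a coroot vector $H_\alpha\in\mathfrak t$. As $p$ is odd, $\mathfrak t=\mathfrak t_\alpha\oplus\Om H_\alpha$ with $\mathfrak t_\alpha=\ker d\alpha$. Let $\ell_\alpha:\g\to\Om$ be the linear form which is $d\alpha$ on $\mathfrak t$ and $0$ on the root vectors.

For a finite $G_F$-module $M$ of $p$-power order let $M^*=\Hom(M,\mu_{p^\infty})$. Given subgroups $L_v\subseteq\coho^1(G_v,M)$, almost all equal to the unramified subgroup, we have a Selmer group $\coho^1_L$ and a dual Selmer group $\coho^1_{L^\perp}\subseteq\coho^1(G_F,M^*)$. We use the following facts from duality theory \cite[Chapters VII, VIII]{NSW}.
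\begin{itemize}
\item[(D1)] The groups of everywhere locally trivial classes in $\coho^2(G_F,M)$ and in $\coho^1(G_F,M^*)$ are dual.
\item[(D2)] Let $(z_v)$ be local classes, almost all in $L_v$. There is a global class congruent to $z_v$ modulo $L_v$ for all $v$ if and only if $\sum_v\inv_v(z_v\cup\psi)=0$ for all $\psi\in\coho^1_{L^\perp}$.
\item[(D3)] $\dfrac{|\coho^1_L|}{|\coho^1_{L^\perp}|}=\dfrac{|\coho^0(G_F,M)|}{|\coho^0(G_F,M^*)|}\displaystyle\prod_v\dfrac{|L_v|}{|\coho^0(G_v,M)|}$.
\item[(D4)] Let $q\nmid p$ and suppose that $G_q$ acts trivially on $M$ and $M^*$. Fix an identification of $\mu_{p^\infty}$ with $\Q_p/\Z_p$. We can and do choose $\tau_q$ so that $\inv_q(z\cup\psi)=\langle\psi(\sigma_q),z(\tau_q)\rangle$ whenever $\psi$ is unramified.
\end{itemize}

\section{Local deformation theory at $q\nmid p$}

We begin with a lemma which is valid at every place $v$. It attaches to any family a substitute for the pair $(C_v,N_v)$.

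Let $\varphi$ be a family through $\rho_v$. Choose formal coordinates $\gamma\in H'(\Om[[x_1,\dots,x_d]])$ at the identity of $H'$, and put $\tilde\varphi=\gamma\varphi\gamma^{-1}$. The logarithmic derivatives of $\tilde\varphi$ at the origin span a submodule $D$ of the module of cocycles $Z^1(G_v,\g)$. It is generated by the derivatives of $\varphi$ and the coboundaries. Let
\[
Z(\varphi)=D[1/p]\cap Z^1(G_v,\g).
\]
This is a free $\Om$-module of rank $d+\delta(\varphi)$.

\begin{defi}
The \emph{defect} of $\varphi$ is the least $b\ge0$ such that $\pi^bZ(\varphi)\subseteq D$.
\end{defi}

Conjugation by $H(\Om)$ changes neither the index nor the defect. The module $Z(\varphi)$ is saturated in the module of all functions $G_v\to\g$. Hence $Z(\varphi)/\pi^m$ embeds in $Z^1(G_v,\g_m)$, and its $\pi^{m-1}$-torsion is the image of $Z(\varphi)/\pi^{m-1}$ under multiplication by $\pi$. It contains all coboundaries, so its image $L_m(\varphi)$ in $\coho^1(G_v,\g_m)$ satisfies
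\begin{equation}\label{eq:size}
\frac{|L_m(\varphi)|}{|\coho^0(G_v,\g_m)|}=\frac{|Z(\varphi)/\pi^m|}{|\g_m|}=|k|^{m\delta(\varphi)}.
\end{equation}

\begin{lemma}\label{preserve}
Let $\varphi$ have defect $b$ and let $m\geq1$. Let $C$ be the set of specializations of $\tilde\varphi$ at points with coordinates in $\pi^{m+b}\Om$. If $r\in C$, $z\in Z(\varphi)$ and $j\ge2b+m$, then $(1+\pi^jz)r$ modulo $\pi^{j+m}$ is the reduction of an element of $C$.
\end{lemma}

\begin{proof}
Write $r=\tilde\varphi(Y)$. Choose an integral vector $w$ such that the logarithmic derivative $\partial_w\tilde\varphi\cdot\tilde\varphi^{-1}$ equals $\pi^bz$ at the origin. At $Y$ it is then congruent to $\pi^bz$ modulo $\pi^{m+b}$. Since $2(j-b)\ge j+m$, Taylor's formula gives
\[
\tilde\varphi(Y+\pi^{j-b}w)\equiv(1+\pi^jz)\,\tilde\varphi(Y)\pmod{\pi^{j+m}}.
\]
The left side lies in $C$ because $j-b\ge m+b$.
\end{proof}

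Now let $q\nmid p$ be a finite place. The first family we need fixes inertia.

\begin{prop}\label{inertia}
Through every $\rho_q:G_q\to H(\Om)$ there is a family of index $0$ whose members agree with $\rho_q$ on $I_q$.
\end{prop}

\begin{proof}
Let $Y_1,\dots,Y_h$ be a basis of $\g^{I_q}$. For $a$ large, $\exp(\pi^a\sum y_iY_i)$ lies in $H'(\Om[[y]])$, and it commutes with $\rho_q(I_q)$. Write $G_q=I_q\rtimes\hat\Z$. Define $\varphi$ to be $\rho_q$ on $I_q$ and to send $\sigma_q$ to $\exp(\pi^a\sum y_iY_i)\rho_q(\sigma_q)$. Then $L(\varphi)=\coho^1(G_q/I_q,\g_E^{I_q})$, which has the same dimension as $\coho^0(G_q,\g_E)$.
\end{proof}

The second family is used at the auxiliary primes. What matters is that its defect is bounded independently of $q$ and of the monodromy.

\begin{prop}\label{steinberg}
Assume that $\theta$ is unramified at $q$. Let $\alpha$ be a root, let $x\in\Om$, and let $t\in\mathbf T(\Om)$ satisfy $\alpha(t)=Nq$, $\nu(t)=\theta(\sigma_q)$ and $\val(\beta(t)-1)\le b$ for all roots $\beta$. Let $\rho_q$ be the tame representation given by
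\[
\rho_q(\sigma_q)=t,\qquad\rho_q(\tau_q)=u_\alpha(x).
\]
There is a family $\varphi$ through $\rho_q$ of index $0$ and defect at most $b$. If $x=0$, then every $z\in Z(\varphi)$ is tame and satisfies $z(\tau_q)\in\Om X_\alpha$ and $\ell_\alpha(z(\sigma_q))=0$.
\end{prop}

\begin{proof}
The relation $\sigma_q\tau_q\sigma_q^{-1}=\tau_q^{Nq}$ is respected because $\alpha(t)=Nq$. Let $x$ vary freely, and multiply $t$ by the universal point of the formal group of the subtorus of $\mathbf T\cap H'$ with Lie algebra $\mathfrak t_\alpha$. This defines $\varphi$. Describe a tame cocycle by its values at $(\sigma_q,\tau_q)$. Then $D$ is spanned by
\[
(Y,0)\ \text{ for }Y\in\mathfrak t_\alpha,\qquad(0,X_\alpha),\qquad\big((1-\beta(t))X_\beta,\ X_\beta-\Ad(u_\alpha(x))X_\beta\big)\ \text{ for all roots }\beta,
\]
since the coboundaries of elements of $\mathfrak t$ are multiples of $(0,X_\alpha)$. So $D$ has $d$ generators. Consider the map $Z(\varphi)\to(\g/\Om H_\alpha)\oplus\Om$ sending $z$ to the class of $z(\sigma_q)$ and the $X_\alpha$-coordinate of $z(\tau_q)$. The image of $D$ contains $\pi^b$ times the target, which is free of rank $d$. Hence $D$ has rank $d$, the map is injective, and $\pi^bZ(\varphi)\subseteq D$. The last assertion holds for the generators of $D$, and so for $Z(\varphi)$.
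\end{proof}

\section{Local deformation theory at $p$}

In this section $H=\GL_n$ and $v\mid p$. The results are only needed for the applications. Families at $v$ come from smooth points of deformation spaces.

\begin{lemma}\label{disc}
Let $R$ be a quotient of the universal lifting ring of $\rrho_v$ with determinant $\theta$, and suppose that $\rho_v$ is a point of $R$. Assume that $R[1/p]$ is formally smooth of dimension $h$ at $\rho_v$, and that its tangent space there contains the coboundaries. Then there is a family through $\rho_v$ of index $h-d$ which factors through $R$.
\end{lemma}

\begin{proof}
Present $R$ as a quotient of a power series ring over $\Om$, with $\rho_v$ at the origin. By the implicit function theorem, the zero locus is parametrized near the origin by convergent power series in $h$ variables $y$. After replacing $y$ by $\pi^ay$ these series are integral. We get a map $R\to\Om[[y]]$ which is an isomorphism on tangent spaces over $E$, so $Z(\varphi)$ has rank $h$.
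\end{proof}

\begin{prop}\label{atp}
\begin{enumerate}
\item If $\coho^2(G_v,\g_E)=0$, there is a family through $\rho_v$ with $L(\varphi)=\coho^1(G_v,\g_E)$. Its index is $[F_v:\Q_p]\,d$.
\item Let $F_v=\Q_p$, $n=2$ and $\rho_v=\varepsilon^a\oplus\varepsilon^{-a}$ with $a\ge1$. Through $\rho_v$ there is a family of index $1$ whose members are crystalline, and a family of index $2$ whose members are Hodge--Tate. In both cases the weights are $\pm a$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The completion of the generic fibre of the universal lifting ring at $\rho_v$ represents the lifts of $\rho_v$ to Artinian $E$-algebras \cite[\S2.3]{Kis09}. It is therefore formally smooth, with tangent space $Z^1(G_v,\g_E)$. Apply Lemma \ref{disc} and the local Euler characteristic formula.

(2) With the determinant fixed, the crystalline lifting ring has formally smooth generic fibre of dimension $4$ \cite[Theorem 3.3.8]{Kis08}. This gives the first family. For the second, part (1) gives a family in $6$ variables whose derivatives span $Z^1(G_v,\g_E)$. The determinant of the Sen operator is an analytic function on it \cite{Sen}. Its differential vanishes on coboundaries, and it does not vanish on all diagonal deformations. Its level set through $\rho_v$ thus gives a family with $Z(\varphi)$ of rank $5$. On this family the Sen operator has the distinct integer eigenvalues $\pm a$, so the members are Hodge--Tate.
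\end{proof}

\section{Global deformation theory}

We now prove the lifting theorem.

\begin{thm}\label{main}
Let $s\ge1$ and let $\rho_s:G_F\to H(\Om/\pi^s)$ be a representation. Let $K$ be the field cut out by the composite of its reduction $\rrho$ with $H(k)\to H^{\mathrm{ad}}(k)$, and assume that $\zeta_p\notin K$. Let $S$ be a finite set of places containing those above $p\infty$ and those where $\rho_s$ or $\theta$ ramifies. For each $v\in S$ let $\rho_v:G_v\to H(\Om)$ lift $\rho_s|_{G_v}$, and let $\varphi_v$ be a family through $\rho_v$. Assume that
\[
\delta:=\sum_{v\in S}\delta(\varphi_v)\ge0.
\]
Then there are a finite set of places $Q$ and a representation $\rho:G_F\to H(\Om)$ such that:
\begin{itemize}
\item $\rho\equiv\rho_s\pmod{\pi^s}$.
\item $\rho$ is unramified outside $S\cup Q$.
\item For every $v\in S$, $\rho|_{G_v}$ is conjugate under $U_s$ to a member of $\varphi_v$.
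\item The image of $\rho$ contains $U_s$.
\end{itemize}
\end{thm}

Before starting we fix some data. The order of the choices is important: everything is fixed before any auxiliary prime is chosen. Let $\Omega/F$ be the abelian extension cut out by $\theta$ and $\varepsilon$. It is unramified outside $S$.

\medskip
\noindent$\bullet$ {\bf Root elements.} As $H'$ is simply connected, the $H_\alpha$ span $\mathfrak t$. Also $\pm H_\alpha$ is congruent to $\Ad(u_\alpha(1))X_{-\alpha}$ modulo root vectors. So we can choose an $\F_p$-basis $X_1,\dots,X_f$ of $\g_1$ of the form
\[
X_i=\Ad(g_i)(x_iX_{\alpha_i}),\qquad g_i\in H'(\Om),\quad x_i\in\Om^\times.
\]

\noindent$\bullet$ {\bf The constant $c$.} The group $U_s$ is compact $p$-adic analytic with semisimple Lie algebra. By Lazard's comparison with Lie algebra cohomology \cite[Chapter V]{Laz} and Whitehead's lemmas, the groups $\coho^a(U_s,\g)$ are finite for $a\le2$. Hence the exponents of $\coho^0(U_s,\g_i)$ and $\coho^1(U_s,\g_i)$ are bounded independently of $i$. By inflation--restriction there is a constant $c$ with the following property. Let $j\ge\max(i,s)$, and let $\Gamma$ be a finite group acting on $\g_i$ through a homomorphism to $H(\Om/\pi^j)$. If a normal subgroup of $\Gamma$ maps isomorphically onto $U_s/U_j$, then $\pi^c\coho^1(\Gamma,\g_i)=0$.

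\medskip
\noindent$\bullet$ {\bf The constants $c'$ and $m$.} The group $U_1$ is Zariski dense in $H'_E$, which acts irreducibly on $\g_E$. So there is a $c'$ such that, for every root $\alpha$, the span of the forms $\ell_\alpha\circ\Ad(g^{-1})$ with $g\in U_1$ contains $\pi^{c'}\Hom(\g,\Om)$. The same then holds when $g$ runs over any coset of $U_1$ in $H'(\Om)$. Put $m=\max(2,s,c+c'+1)$.

\medskip
\noindent$\bullet$ {\bf Frobenius elements and the constant $b$.} For each root $\alpha$, the map $(\alpha,\nu):\mathbf T\to\mathbb G_m\times H/H'$ is a surjection of tori, and so it is open on $E$-points. Take an element of $G_F$ on which $\varepsilon$ has infinite order, and let $\sigma_0$ be a sufficiently divisible power of it. Then:
\begin{itemize}
\item[--] $\sigma_0$ is killed by every homomorphism $G_F\to H(\Om/\pi^j)$ with $j\le m$;
\item[--] $\varepsilon(\sigma_0)\equiv1\pmod{p^m}$ and $\varepsilon(\sigma_0)\ne1$;
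\item[--] for each $\alpha$ there is $t_\alpha\in\mathbf T(\Om)$ with $t_\alpha\equiv1\pmod{\pi^m}$, $\alpha(t_\alpha)=\varepsilon(\sigma_0)$ and $\nu(t_\alpha)=\theta(\sigma_0)$.
\end{itemize}
Every root $\beta\neq\pm\alpha$ is nontrivial on the identity component of the kernel of $(\alpha,\nu)$. So we can move $t_\alpha$ slightly to arrange that $\beta(t_\alpha)\ne1$ for all roots $\beta$. Let $b$ be the largest of the numbers $\val(\beta(t_\alpha)-1)$. We call a representation $G_q\to H(\Om)$ \emph{auxiliary} if it is $H'(\Om)$-conjugate to one of those in Proposition \ref{steinberg}, with this value of $b$.

\medskip
\noindent$\bullet$ {\bf The exponent $N$.} Let $B$ be the maximum of $b$ and the defects of the $\varphi_v$. Choose $N\ge2B+2m$ so large that $U_{N+1-m}$ lies in the Frattini subgroup of the finitely generated pro-$p$ group $U_s$.

\subsection{Reaching the exponent $N$}

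The lifts $\rho_j:G_F\to H(\Om/\pi^j)$ of $\rho_s$ that we construct will satisfy
\begin{equation}\label{eq:big}
\rho_j(G_\Omega)\supseteq U_s/U_j.
\end{equation}
For $j=s$ this is no condition. It provides the Frobenius elements we need.

\begin{lemma}\label{frob}
Let $j\ge s$ and let $\rho_j$ satisfy $(\ref{eq:big})$.
\begin{enumerate}
\item For every root $\alpha$ and every $g\in H'(\Om)$ there is $\sigma\in\sigma_0G_\Omega$ with $\rho_j(\sigma)=gt_\alpha g^{-1}$.
\item There is a finite subextension $\Omega_j$ of $\Omega/F$, which contains $\mu_{p^m}$ and through which $\theta$ modulo $\pi^{j+1}$ factors, with the following property. If $q\notin S$ and $\sigma_q=\sigma_0$ on $\Omega_j$, then for every $\alpha$ there is $t\equiv t_\alpha\pmod{\pi^{j+1}}$ satisfying the hypotheses of Proposition \ref{steinberg} at $q$.
\end{enumerate}
\end{lemma}

\begin{proof}
The element $\rho_j(\sigma_0)^{-1}gt_\alpha g^{-1}$ is killed by $\nu$ and is trivial modulo $\pi^{\min(j,m)}$. So it lies in $U_s/U_j$, and (1) follows from (\ref{eq:big}). If $\Omega_j$ is large, then $(Nq,\theta(\sigma_q))$ is as close as we wish to $(\alpha,\nu)(t_\alpha)$. Since $(\alpha,\nu)$ is open, we find a preimage $t\equiv t_\alpha\pmod{\pi^{\max(j,b)+1}}$. This gives (2).
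\end{proof}

The hypothesis on $\zeta_p$ is used only through the next lemma.

\begin{lemma}\label{central}
Let $\rho'$ be a lift of $\rrho$ modulo $\pi^j$. Let $K'$ be the compositum of the field cut out by $\rho'$ with a finite subextension of $\Omega/F$ containing $\mu_{p^m}$. For $i,i'\le\min(j,m)$ the following hold.
\begin{enumerate}
\item $\coho^0(G_F,\g_i^*)=0$, and a nonzero class in $\coho^1(G_F,\g_i^*)$ restricts to a nonzero homomorphism on $G_{K'}$.
\item An extension of $K'$ cut out by finitely many classes in $\coho^1(G_F,\g_i)$ is linearly disjoint from one cut out by finitely many classes in $\coho^1(G_F,\g_{i'}^*)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $\zeta_p\notin K$, there is $\gamma\in\Gal(K'/K)$ of order prime to $p$ acting nontrivially on $\mu_p$. The image of $\rho'(\gamma)$ in $H^{\mathrm{ad}}(\Om/\pi^j)$ is trivial modulo $\pi$. It therefore has $p$-power order, and so it is trivial. As $\Omega/F$ is abelian, $\gamma$ is central in $\Gal(K'/F)$. It acts trivially on $\g_i$, and it acts on $\g_i^*$ by a scalar which is not $1$ modulo $p$. Hence all the cohomology of $\Gal(K'/F)$ with coefficients in $\g_i^*$ vanishes, which gives (1). In (2), $\gamma$ acts trivially on the Galois group of the first extension and by this scalar on that of the second. So the two groups have no nontrivial common $G_F$-equivariant quotient.
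\end{proof}

We can now produce global classes with prescribed behaviour both at the old places and at the new ones.

\begin{prop}\label{double}
Let $K'$ be as in Lemma \ref{central}, and let $T\supseteq S$ be a finite set containing the places ramified in $K'$. Suppose given classes $z_v\in\coho^1(G_v,\g_1)$ for $v\in T$, elements $Y_1,\dots,Y_f\in\g_1$, and elements $\sigma_1,\dots,\sigma_f\in\Gal(K'/F)$ acting trivially on $\g_1$ and $\mu_p$. Then there are $2f$ distinct places $q_i,q_i'\notin T$ and a class $h\in\coho^1(G_F,\g_1)$ such that:
\begin{itemize}
\item $h|_{G_v}=z_v$ for $v\in T$, and $h$ is unramified outside $T$ and the new places.
\item For $q\in\{q_i,q_i'\}$ we have $\sigma_q=\sigma_i$ on $K'$, $h(\sigma_q)=Y_i$ and $h(\tau_q)=X_i$.
\end{itemize}
\end{prop}

\begin{proof}
We construct a sequence of disjoint tuples of places $(q_{l,1},\dots,q_{l,f})$, $l=1,2,\dots$, with $\sigma_{q_{l,i}}=\sigma_i$ on $K'$, together with classes $h_l$. Let $T_l$ be the union of $T$ and the tuples before the $l$-th, and put $s_{l,i}=h_l(\sigma_{q_{l,i}})$. We require:
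\begin{enumerate}
\item[(a)] $h_l|_{G_v}=z_v/2$ for $v\in T$.
\item[(b)] $h_l$ is unramified outside $T$ and the $l$-th tuple, and $h_l(\tau_{q_{l,i}})=X_i$.
\item[(c)] $h_l(\sigma_{q_{l',i}})=Y_i-s_{l',i}$ for all $l'<l$ and all $i$.
\item[(d)] $h_{l'}(\sigma_{q_{l,i}})=Y_i-s_{l',i}$ for all $l'<l$ and all $i$.
\end{enumerate}

Suppose that this has been done before $l$. Conditions (a), (b) and (c) prescribe a local class $w_v$ at every $v\in T_l$. Let $\Psi=\coho^1(G_{F,T_l},\g_1^*)$, a finite group. By (D2) and (D4), a class $h_l$ satisfying these three conditions exists provided that
\begin{equation}\label{eq:recip}
\sum_{i=1}^f\langle\psi(\sigma_{q_{l,i}}),X_i\rangle=-\sum_{v\in T_l}\inv_v(w_v\cup\psi)\qquad\text{for all }\psi\in\Psi.
\end{equation}
Lift each $\sigma_i$ to $G_F$, and look for Frobenius elements of the form $\sigma_i\kappa_i$ with $\kappa_i\in G_{K'}$. Since $\sigma_i$ acts trivially on $\g_1$ and $\g_1^*$, every class under consideration is additive on the product $\sigma_i\kappa_i$.

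The homomorphism $G_{K'}^f\to\Hom(\Psi,\F_p)$ sending $(\kappa_i)$ to $\psi\mapsto\sum_i\langle\psi(\kappa_i),X_i\rangle$ is surjective. Indeed, the $X_i$ span $\g_1$, so a class $\psi$ killed by its image vanishes on $G_{K'}$. It is then $0$ by Lemma \ref{central}(1). Thus (\ref{eq:recip}) can be satisfied.

The homomorphism $(h_{l'})_{l'<l}:G_{K'}\to\g_1^{l-1}$ is also surjective. Indeed, by (b), $\tau_{q_{l',i}}$ maps to the vector with $X_i$ in position $l'$ and $0$ elsewhere. Thus (d) can be satisfied.

By Lemma \ref{central}(2), both requirements can be met by the same $\kappa_i$. Chebotarev's theorem then gives the $l$-th tuple, and the construction continues.

As $\g_1^f$ is finite, there are $l'<l$ with $s_{l',i}=s_{l,i}$ for all $i$. Take $h=h_{l'}+h_l$ and these two tuples. By (c) and (d), $h$ takes the value $Y_i$ at the $i$-th Frobenius element of each tuple. The other properties follow from (a) and (b).
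\end{proof}

\begin{thm}\label{toN}
For every $j\ge s$ there are a finite set $Q_j$ disjoint from $S$ and a lift $\rho_j:G_{F,S\cup Q_j}\to H(\Om/\pi^j)$ of $\rho_s$ satisfying $(\ref{eq:big})$, such that for each $v\in S\cup Q_j$ the restriction $\rho_j|_{G_v}$ is the reduction of a representation $r_v:G_v\to H(\Om)$ of the following kind. For $v\in S$ it is a $U_s$-conjugate of $\rho_v$. For $v\in Q_j$ it is auxiliary.
\end{thm}

\begin{proof}
The case $j=s$ is trivial. Assume the statement for $j$. The obstruction to lifting $\rho_j$ modulo $\pi^{j+1}$ lies in $\coho^2(G_F,\g_1)$. It vanishes at every place, because $\rho_j$ is either unramified there or lifts to $r_v$. By Lemma \ref{central}(1) and Chebotarev's theorem, $\coho^1(G_F,\g_1^*)$ has no nonzero locally trivial class. By (D1), $\rho_j$ has a lift $\rho'$ modulo $\pi^{j+1}$.

Let $K'$ be the compositum of $\Omega_j$ and the field cut out by $\rho'$. Let $T$ be the union of $S\cup Q_j$ and the ramification set of $\rho'$. For $v\in S\cup Q_j$, choose $z_v$ with $(1+\pi^jz_v)\rho'|_{G_v}\equiv r_v\pmod{\pi^{j+1}}$. For the other $v\in T$, choose $z_v$ so that $(1+\pi^jz_v)\rho'|_{G_v}$ is unramified. By Lemma \ref{frob}(1) there are $\sigma_i\in\sigma_0G_\Omega$ and $Y_i\in\g_1$ with
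\[
(1+\pi^jY_i)\rho'(\sigma_i)\equiv g_it_{\alpha_i}g_i^{-1}\pmod{\pi^{j+1}}.
\]
These $\sigma_i$ act trivially on $\g_1$ and $\mu_p$. Let $h$ be a cocycle given by Proposition \ref{double}, put $\rho_{j+1}=(1+\pi^jh)\rho'$, and add the $2f$ new places to $Q_j$.

At the places of $S\cup Q_j$, $\rho_{j+1}$ is the reduction of a $U_j$-conjugate of $r_v$. At the other places of $T$ it is unramified. At a new place $q$ of index $i$ we have
\[
\rho_{j+1}(\sigma_q)=g_it_{\alpha_i}g_i^{-1},\qquad\rho_{j+1}(\tau_q)=g_iu_{\alpha_i}(\pi^jx_i)g_i^{-1}.
\]
By Lemma \ref{frob}(2), this is the reduction of an auxiliary representation. Finally, these $\tau_q$ lie in $G_\Omega$ and their images generate $U_j/U_{j+1}$. Since $\rho_{j+1}(G_\Omega)\subseteq H'(\Om/\pi^{j+1})$, condition (\ref{eq:big}) passes from $j$ to $j+1$.
\end{proof}

\subsection{Beyond the exponent $N$}

Fix $\rho_N$ as in Theorem \ref{toN} and put $T=S\cup Q_N$. Through each $r_v$ with $v\in T$ we have a family: a conjugate of $\varphi_v$ if $v\in S$, and a conjugate of the family of Proposition \ref{steinberg} otherwise. We denote all of them by $\varphi_v$, and we put $Z_v=Z(\varphi_v)$. Their defects are at most $B$ and their indices add up to $\delta$. These facts remain true whenever we add to $T$ a place where $\rho_N$ is the reduction of an auxiliary representation.

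For $i\le m$, consider the local conditions $L_i(\varphi_v)$ at $v\in T$ and the unramified conditions elsewhere. Let $\Psi_i\subseteq\coho^1(G_F,\g_i^*)$ be the dual Selmer group. In place of the Selmer group we use the module of cocycles
\[
\T_i=\{z\in Z^1(G_{F,T},\g_i)\ :\ z|_{G_v}\in Z_v/\pi^i\text{ for all }v\in T\}.
\]
For $\psi\in\coho^1(G_F,\g_m^*)$ let $\bar\psi\in\coho^1(G_F,\g_1^*)$ be its image under the map dual to $\pi^{m-1}:\g_1\to\g_m$. By Lemma \ref{central}(1), the maps $\coho^1(G_F,\g_i^*)\to\coho^1(G_F,\g_m^*)$ are injective. It follows that $\bar\psi=0$ if and only if $\pi^{m-1}\psi=0$, and that this holds if and only if $\psi$ comes from $\coho^1(G_F,\g_{m-1}^*)$.

For a finite $\Om/\pi^m$-module $W$, let $\fr(W)$ be its number of free cyclic summands. Thus $|W|/|W[\pi^{m-1}]|=|k|^{\fr(W)}$.

\begin{lemma}\label{count}
We have $\fr(\T_m)=d+\delta+\fr(\Psi_m)$.
\end{lemma}

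\begin{proof}
The module $\T_i$ is an extension of the Selmer group by the group of coboundaries, which has order $|\g_i|/|\coho^0(G_F,\g_i)|$. By (D3), (\ref{eq:size}) and Lemma \ref{central}(1),
\[
|\T_i|=|\Psi_i|\cdot|k|^{i(d+\delta)}.
\]
Since the $Z_v$ are saturated, $\T_m[\pi^{m-1}]\simeq\T_{m-1}$. Each local condition for $\g_m$ maps onto the one for $\g_{m-1}$, so $\Psi_m[\pi^{m-1}]\simeq\Psi_{m-1}$. Now compare the cases $i=m$ and $i=m-1$.
\end{proof}

\begin{prop}\label{kill}
After adding to $T$ finitely many places where $\rho_N$ is the reduction of an auxiliary representation, we have $\bar\psi=0$ for all $\psi\in\Psi_m$.
\end{prop}

\begin{proof}
Suppose that $\psi\in\Psi_m$ has $\bar\psi\ne0$. We find a place whose addition makes the finite module $\T_m$ strictly smaller. This is enough.

Let $K'$ be the compositum of $\Omega_N$ and the field cut out by $\rho_N$, and let $\Gamma=\Gal(K'/F)$. By (\ref{eq:big}), the normal subgroup of $\Gamma$ which fixes $\Omega_N$ and is killed by $\rho_s$ maps isomorphically onto $U_s/U_N$. Hence $\pi^c\coho^1(\Gamma,\g_m)=0$.

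We claim that there are $z\in\T_m$ and $\kappa_1\in G_{K'}$ with $\pi^{c'}z(\kappa_1)\ne0$. Otherwise $\pi^{c'}\T_m$ consists of cocycles of $\Gamma$, and $\pi^{c+c'}\T_m$ consists of coboundaries. It is then generated by $d$ elements. But $m>c+c'$, and $\fr(\T_m)\ge d+1$ by Lemma \ref{count}, since $\delta\ge0$ and $\fr(\Psi_m)\geq1$. This contradiction proves the claim.

By Lemma \ref{central}(1) there are $\kappa_2\in G_{K'}$ and an index $i$ with $\langle\bar\psi(\kappa_2),X_i\rangle\ne0$. Put $\alpha=\alpha_i$. By the choice of $c'$ there is $g\in g_iU_1$ such that the form $\ell=\ell_\alpha\circ\Ad(g^{-1})$ does not vanish on $z(\kappa_1)$. Take $\sigma\in\sigma_0G_\Omega$ with $\rho_N(\sigma)=gt_\alpha g^{-1}$. It acts trivially on $\g_m$ and $\g_m^*$.

By Lemma \ref{central}(2), for $\kappa\in G_{K'}$ we can choose $z(\kappa)\in\{0,z(\kappa_1)\}$ and $\bar\psi(\kappa)\in\{0,\bar\psi(\kappa_2)\}$ independently. One of the four choices makes both $\ell(z(\sigma\kappa))$ and $\langle\bar\psi(\sigma\kappa),X_i\rangle$ nonzero. So there is a place $q\notin T$ with $\sigma_q=\sigma$ on $K'$ and
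\[
\ell(z(\sigma_q))\ne0,\qquad\langle\bar\psi(\sigma_q),X_i\rangle\ne0.
\]
By Lemma \ref{frob}(2), $\rho_N|_{G_q}$ is the reduction of the conjugate by $g$ of a representation as in Proposition \ref{steinberg}, with $x=0$. Add $q$ to $T$, with the corresponding family.

Let $z'$ lie in the new module $\T_m$. Then $z'(\tau_q)$ is a multiple of $\Ad(g)X_\alpha$, and $\ell(z'(\sigma_q))=0$. If $z'(\tau_q)\ne0$, some $\Om$-multiple $z''$ of $z'$ has $z''(\tau_q)=\pi^{m-1}X_i$. By (D4), $\inv_q(z''\cup\psi)=\langle\bar\psi(\sigma_q),X_i\rangle\ne0$. All the other local invariants of $z''\cup\psi$ vanish, which contradicts global reciprocity. So $z'$ is unramified at $q$ and belongs to the old module $\T_m$. The new module is therefore contained in the old one, and it does not contain $z$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Enlarge $T$ as in Proposition \ref{kill}. For $v\in T$ let $C_v$ be the set attached to $\varphi_v$ and $m$ by Lemma \ref{preserve}. Let $j\ge N$. Suppose that $\rho_j$ is a representation modulo $\pi^j$ which is unramified outside $T$ and congruent to $\rho_N$ modulo $\pi^{N+1-m}$, and that $\rho_j|_{G_v}$ is the reduction of some $r_v\in C_v$ for each $v\in T$. Put $i=j+1-m$, so that $i\ge2B+m$. We construct $\rho_{j+1}$ with the same properties and with $\rho_{j+1}\equiv\rho_j\pmod{\pi^i}$.

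As in the proof of Theorem \ref{toN}, $\rho_j$ has a lift $\rho'$ modulo $\pi^{j+1}$. For $v\notin T$ let $r_v$ be an unramified lift of $\rho_j|_{G_v}$ modulo $\pi^{j+1}$, equal to $\rho'|_{G_v}$ if this is unramified. For every $v$ define $z_v\in Z^1(G_v,\g_1)$ by
\[
r_v\equiv(1+\pi^jz_v)\rho'|_{G_v}\pmod{\pi^{j+1}}.
\]
Almost all the $z_v$ are zero. For $\psi\in\Psi_m$ we have $\inv_v(\pi^{m-1}z_v\cup\psi)=\inv_v(z_v\cup\bar\psi)=0$. By (D2) there is a cocycle $h\in Z^1(G_F,\g_m)$ such that $h|_{G_v}-\pi^{m-1}z_v$ lies in $Z_v/\pi^m$ for $v\in T$ and is unramified for $v\notin T$. Since $i\ge m$, the formula $\rho_{j+1}=(1+\pi^ih)\rho'$ defines a representation modulo $\pi^{j+1}$, and
\[
\rho_{j+1}|_{G_v}=\big(1+\pi^i(h|_{G_v}-\pi^{m-1}z_v)\big)\,r_v.
\]
This is unramified for $v\notin T$. For $v\in T$ it is the reduction of an element of $C_v$, by Lemma \ref{preserve}.

The $\rho_j$ converge to a representation $\rho:G_{F,T}\to H(\Om)$ which is congruent to $\rho_N$ modulo $\pi^{N+1-m}$. In particular it lifts $\rho_s$. The set $C_v$ is parametrized by a compact ball, so $\rho|_{G_v}\in C_v$. For $v\in S$ this says that $\rho|_{G_v}$ is $U_s$-conjugate to a member of the given family. By (\ref{eq:big}), the closed subgroup $\rho(G_\Omega)\cap U_s$ maps onto $U_s/U_{N+1-m}$. By the choice of $N$ it equals $U_s$.
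\end{proof}

As a first consequence we can prescribe inertia over any base field, with no condition at the infinite places.

\begin{coro}\label{anyF}
Let $H=\GL_n$, and let $\rho_s$, $S$ and the lifts $\rho_v$ be as in Theorem \ref{main}. Assume that $\coho^2(G_v,\g_E)=0$ for $v\mid p$. Then $\rho_s$ has a finitely ramified lift $\rho$ to $\Om$ such that $\rho|_{I_v}\simeq\rho_v|_{I_v}$ over $\Om$ for every finite $v\in S$ not above $p$.
\end{coro}

\begin{proof}
Use Propositions \ref{inertia} and \ref{atp}(1), and the constant families at the infinite places. The sum of the indices is $[F:\Q]d-\sum_{v\mid\infty}\dim\coho^0(G_v,\g_E)$, which is nonnegative.
\end{proof}

\begin{remark}
In the setting of \cite{Cam} we have $F=\Q$, $p>5$, and the image of $\rrho$ contains $\SL_2(k)$. The largest abelian subextension of $K/\Q$ then has degree at most $2$, so the hypothesis $\zeta_p\notin K$ holds.
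\end{remark}

\section{Globalization}

We now start from local data alone. We take $H=\GL_n$ with $n\geq2$, so $d=n^2-1$, and we allow finite extensions of $\Om$. We say that a representation has \emph{big image} if its image contains an open subgroup of $\SL_n(\Om')$ for some finite extension $\Om'$ of $\Om$. Such a representation is irreducible on every open subgroup.

\begin{thm}\label{globalize}
Assume that $\zeta_p\notin F$, and let $\theta:G_F\to\Om^\times$ be finitely ramified. Let $V$ be a finite set of places containing the infinite ones, such that each finite place of $V$ has residue characteristic $p$ or greater than $n$. For $v\in V$ let $\varphi_v$ be a family through a representation $r_v:G_v\to\GL_n(\Om)$ of determinant $\theta|_{G_v}$. Assume that
\[
\sum_{v\in V}\delta(\varphi_v)+d\sum_{w\mid p,\ w\notin V}[F_w:\Q_p]\ \ge\ 0.
\]
Then there is a finitely ramified $\rho:G_F\to\GL_n(\Qpb)$ with big image such that, for all $v\in V$, $\rho|_{G_v}$ is isomorphic to a member of $\varphi_v$, with parameters in a finite extension of $\Om$. The determinant of $\rho$ equals $\theta$ up to a character of finite order.
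\end{thm}

\begin{proof}
We construct a residual representation to which Theorem \ref{main} applies. The first step makes essential use of ramified coefficients.

\medskip
\noindent$\bullet$ {\bf Semisimple reduction.} After enlarging $\Om$ and changing basis, each $r_v$ is block upper triangular modulo $\pi$, with absolutely irreducible diagonal blocks. Adjoin $\varpi=\pi^{1/n}$ and conjugate by the matrix which is the scalar $\varpi^{-i}$ on the $i$-th block. This gives an integral representation with semisimple reduction. The family stays integral if we first replace $y$ by $\pi y$, and its index does not change. So we may assume that each $\bar r_v$ is a sum of absolutely irreducible representations.

\medskip
\noindent$\bullet$ {\bf The local reductions are monomial.} Let $v\in V$ be finite. Wild inertia acts trivially on $\bar r_v$ if $v\mid p$. Otherwise it acts by characters, since the residue characteristic exceeds $n$. So the image of $\bar r_v$, and each of its subgroups, is an extension of a metacyclic group by an abelian group.

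In a primitive irreducible representation of such a group over $\overline k$, the abelian normal subgroups of the image act by scalars, by Clifford's theorem. The image is therefore supersolvable. A nonabelian supersolvable group has a noncentral abelian normal subgroup, so the image is abelian and the representation is a character.

Enlarging $k$, we conclude that $\bar r_v\simeq\bigoplus_w\Ind_{G_{L_w}}^{G_v}\bar\chi_w$ for an \'etale $F_v$-algebra $L_v=\prod_wL_w$ of degree $n$ and characters $\bar\chi_w$. At the infinite places the same holds with $L_v=F_v^n$.

\medskip
\noindent$\bullet$ {\bf A global residual representation.} Choose a finite set $W$ of finite places, disjoint from $V$, such that $V\cup W$ contains the places above $p$ and those where $\theta$ ramifies. Include in $W$ a place $v_0$ with $\zeta_p\notin F_{v_0}$. By weak approximation and Krasner's lemma there is an \'etale $F$-algebra $L$ of degree $n$ with $L\otimes F_v\simeq L_v$ for $v\in V$, and which is split at the places of $W$.

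By the Grunwald--Wang theorem \cite[Chapter X]{AT} there is a Hecke character $\chi$ of $L$, of finite order prime to $p$, whose components are the Teichm\"uller lifts of the $\bar\chi_w$ above $V$ and are trivial above $W$. (The special case of that theorem only doubles the order.) Let $\rho_0=\Ind_L^F\chi$, summed over the factors of $L$, and enlarge $\Om$ so that it takes values in $\GL_n(\Om)$. Let $\rrho$ be its reduction. Then $\rrho|_{G_v}\simeq\bar r_v$ for $v\in V$, and after conjugating $r_v$ we have equality. Also $\rho_0$ is trivial on $G_w$ for $w\in W$. In particular $v_0$ splits completely in the field $K$ attached to $\rrho$, so $\zeta_p\notin K$.

\medskip
\noindent$\bullet$ {\bf The remaining local lifts.} Let $\theta_1$ be the pro-$p$ part of $\theta$, and put $\theta'=\theta_1\det\rho_0$. Since $\det\rho_0$ has order prime to $p$, we have $\theta'=\theta$ on $G_v$ for $v\in V$. We use $\theta'$ as the fixed determinant. Let $S$ be the union of $V$, $W$ and the ramification set of $\rho_0$.

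For $w\in W$, lift $\rrho|_{G_w}$ by $\mathrm{diag}(\theta_1\eta^{1-n},\eta,\dots,\eta)$, where $\eta$ is unramified and residually trivial. If $w\mid p$, choose $\eta$ with $\theta_1\eta^{-n}\ne\varepsilon^{\pm1}$. Then $\coho^2(G_w,\g_E)=0$ by local duality. At a place $w\in S$ outside $V\cup W$, the character $\theta_1$ is unramified. After enlarging $\Om$ it has an unramified, residually trivial $n$-th root $\eta$ on $G_w$, and we take the lift $\rho_0|_{G_w}\otimes\eta$.

At the places of $S\smallsetminus V$, use the families of Proposition \ref{atp}(1) above $p$ and those of Proposition \ref{inertia} elsewhere. The sum of all the indices is the quantity in the statement. Theorem \ref{main}, with $s=1$, gives $\rho$.
\end{proof}

Taking all the families to be constant gives the analogue of the Grunwald--Wang theorem. Below, $r_2$ is the number of complex places of $F$, and $h^0(r)=\dim\coho^0(G_v,\ad^0r)$.

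\begin{coro}\label{GW}
Assume that $\zeta_p\notin F$. Let $P$ be a finite set of finite places, each of residue characteristic $p$ or greater than $n$. For each $v$ which is in $P$ or is real, let $r_v:G_v\to\GL_n(\Qpb)$ be a representation. Assume that the $\det r_v$ are restrictions of one finitely ramified character of $G_F$, and that
\[
\sum_{v\in P}h^0(r_v)+(n^2-1)\sum_{v\in P,\ v\mid p}[F_v:\Q_p]\ \le\ (n^2-1)\,r_2+\sum_{v\text{ real}}\big(n^2-1-h^0(r_v)\big).
\]
Then there is a finitely ramified $\rho:G_F\to\GL_n(\Qpb)$ with big image such that $\rho|_{G_v}\simeq r_v$ for all these $v$.
\end{coro}

\begin{proof}
Each $r_v$ is conjugate to a representation over the ring of integers of a finite extension of $\Q_p$. Its constant family has index $-h^0(r_v)$, and at a complex place the index is $-d$. Since $[F:\Q]$ is $2r_2$ plus the number of real places, the inequality is that of Theorem \ref{globalize}.
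\end{proof}

The condition on determinants is clearly necessary. Over an imaginary quadratic field it is automatic.

\begin{coro}\label{imag}
Let $F$ be an imaginary quadratic field in which the odd prime $p=\p\bar\p$ splits. Let $r:G_\p=G_{\Q_p}\to\GL_n(\Qpb)$ be a representation whose endomorphisms are scalars. Then $r$ is the restriction of a finitely ramified representation of $G_F$ with big image.
\end{coro}

\begin{proof}
We have $\zeta_p\notin F$ and $h^0(r)=0$, so the inequality of Corollary \ref{GW} for $P=\{\p\}$ is an equality. It remains to extend an arbitrary character $\lambda$ of $G_\p$ to a finitely ramified character of $G_F$. This also settles the case $n=1$ of the statement in the introduction.

The spaces $\Hom(G_F,\Qpb)$ and $\Hom(G_\p,\Qpb)$ both have dimension $2$. We check that restriction is injective. By class field theory, a global homomorphism is determined by its restrictions $a\log_\p$ and $a'\log_{\bar\p}$ to the local units at $\p$ and $\bar\p$. Suppose that it vanishes on $G_\p$, so that $a=0$. Evaluating it on a generator $x$ of a power of $\p$ gives $a'\log_{\bar\p}(x)=0$. As $x$ is not a root of unity, $a'=0$.

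So $\log\lambda$ extends to $G_F$, and the extension factors through the Galois group of the $\Z_p^2$-extension of $F$. The logarithm maps the principal units of $\Qpb$ onto $\Qpb$, so this extension is the logarithm of a character $\lambda_0$ unramified outside $p$. The character $\lambda\lambda_0^{-1}$ of $G_\p$ has finite order, and it extends to a finite order character of $G_F$ by the Grunwald--Wang theorem.
\end{proof}

Over $\Q$ the inequality of Corollary \ref{GW} fails when $p\in P$. Adding a complement which is free to move restores it.

\begin{coro}\label{summand}
Let $p$ be odd, $F$ any number field and $v\mid p$. Every representation $r:G_v\to\GL_n(\Qpb)$, $n\geq1$, is a direct summand of $\rho|_{G_v}$ for a finitely ramified representation $\rho$ of $G_F$ with big image, of dimension $5n[F_v:\Q_p]$.
\end{coro}

\begin{proof}
The representation $r$ is a direct summand of the restriction to $G_v$ of $\Ind_{G_v}^{G_{\Q_p}}r$. So we may assume that $F=\Q$. Put $e=4n$ and
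\[
r'=(\det r)^{-1}\eta^{1-e}\oplus\eta^{\oplus(e-1)}.
\]
Here $\eta$ is an unramified character, chosen so that $r'$ has no constituent in common with $r$ and so that $\eta^e\det r\ne\varepsilon^{\pm1}$. Then $r\oplus r'$ has trivial determinant and $\coho^2(G_p,\ad^0r')=0$. Let $\varphi'$ be the family of Proposition \ref{atp}(1) through $r'$, and put $\varphi_p=r\oplus\varphi'$. We have
\[
\dim L(\varphi_p)=e^2-1+h^0(r'),\qquad h^0(r\oplus r')=\dim\mathrm{End}(r)+h^0(r').
\]
Hence $\delta(\varphi_p)\ge15n^2-1$.

At the real place take an involution with $a$ eigenvalues $1$ and $a'$ eigenvalues $-1$, where $a+a'=5n$, $a'$ is even and $|a-a'|\le2$. Its index is $1-a^2-a'^2\ge-25n^2/2-1$. The sum of the two indices is at least $5n^2/2-2>0$. Theorem \ref{globalize} applies, in dimension $5n$, with $V=\{p,\infty\}$ and $\theta=1$.
\end{proof}

\begin{remark}
Every compact $p$-adic Lie group has a faithful $p$-adic representation. So Corollary \ref{summand} shows that, for odd $p$, every $p$-adic Lie extension of $\Q_p$ is contained in a completion of a finitely ramified $p$-adic Lie extension of $\Q$. For comparison, Chenevier and Clozel \cite{CC} realize every finite extension of $\Q_p$ inside a completion of a number field ramified at two given primes.
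\end{remark}

We end with an application of families which are neither points nor whole deformation spaces. For a representation of an imaginary quadratic field coming from a pure motive, Hodge symmetry relates the Hodge--Tate weights at $\p$ and at $\bar\p$. No such relation holds if the de Rham condition is weakened to the Hodge--Tate condition at just one of the two primes.

\begin{coro}\label{HT}
Let $F$ and $p$ be as in Corollary \ref{imag}, and let $a,a'\ge1$ be arbitrary integers. There is a finitely ramified $\rho:G_F\to\GL_2(\Qpb)$ with big image which is crystalline at $\p$ with weights $\pm a$, and Hodge--Tate at $\bar\p$ with weights $\pm a'$.
\end{coro}

\begin{proof}
Apply Theorem \ref{globalize} with $\theta=1$, $V=\{\p,\bar\p,\infty\}$ and the two families of Proposition \ref{atp}(2). The indices are $1$, $2$ and $-3$.
\end{proof}

\end{document}
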